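\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jd}{\langle d\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sa}{\mathsf{a}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The anisotropic Calder\'on problem for $C^{1,1}$ metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

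\begin{abstract}
We prove that a $C^{1,1}$ Riemannian metric on a compact connected manifold of dimension $n\geq3$ is determined up to isometry by its Dirichlet-to-Neumann map on any open part of the boundary. The competing metric only needs to be $C^{1,\alpha}$ for some $\alpha>0$, and there is no geometric or smallness assumption. For general metrics, uniqueness was previously available in the $C^\infty$ category. The main tools are an $L^2$ existence theorem of H\"ormander type for two Laplace operators on a product of Cartan--Hadamard manifolds, and an $L^p$ Carleman estimate for the moments of an operator that transfers harmonic functions from one metric to the other.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on \cite{Ca80} asked whether the conductivity of a body can be found from electrical measurements on its surface. For matrix conductivities in dimension $n\geq3$ this is a question about Riemannian metrics. Let $M$ be a compact connected smooth manifold with boundary, let $g$ be a metric on $M$, and let $\Gamma\subset\p M$ be open and nonempty. For $f\in C_c^\infty(\Gamma)$, let $u^f$ be the $g$-harmonic function with boundary value $f$. The local Dirichlet-to-Neumann map is the bilinear form
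\[
\Lambda_{g,\Gamma}(f,f')=\int_M\langle du^f,du^{f'}\rangle_g\,dV_g,\qquad f,f'\in C_c^\infty(\Gamma).
\]

\begin{Question}[Anisotropic Calder\'on problem]\label{q_main}
Does $\Lambda_{g,\Gamma}$ determine $(M,g)$ up to an isometry fixing $\Gamma$? How much regularity of $g$ does this require?
\end{Question}

For real analytic metrics the answer is positive \cite{LU89,LU01,LLS20}. For smooth metrics, most work has concerned a fixed conformal class, where one tries to show that products of solutions form a complete set. This was done in Euclidean space in \cite{SU87} and on certain conformally transversally anisotropic manifolds in \cite{DKSU09,DKLS16}. The linearized problem was solved on K\"ahler manifolds with enough holomorphic functions in \cite{GST19,LS24}, and on analytic manifolds in \cite{BLU26}. In \cite{LS24}, Liimatainen and Salo sought an approach that would work without complex geometrical optics solutions. They combined the Stone--Weierstrass theorem with H\"ormander's $L^2$ estimates, but still needed a complex structure.

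In 2026, rigidity of smooth metrics close to Euclidean or conformally Euclidean ones was proved in \cite{Li26,MS26}. The preprint \cite{OA26a} then answered the first part of Question \ref{q_main} for all $C^\infty$ metrics. Its proof converts an $L^2$ bound into pointwise bounds for several derivatives by interpolation, and this step relies on high regularity.

Much less is known about the second part of the question. In planar domains, bounded measurable coefficients suffice for full data \cite{ALP05}. In higher dimensions the low regularity theory has dealt mainly with scalar conductivities, see \cite{CR16} and the references there. Some regularity is necessary: uniqueness fails for certain H\"older continuous metrics with local data \cite{DKN20}, and for bounded measurable scalar conductivities in $\R^3$ \cite{OA26b}.

We show that two bounded derivatives are enough in every dimension, and that only one of the two metrics needs to have them. Let $C^2_*$ be the Zygmund class of $C^1$ functions whose first derivatives $f$ satisfy $|f(x+z)+f(x-z)-2f(x)|\leq C|z|$. Thus $C^{1,1}\subset C^2_*\subset C^{1,\alpha}$ for all $\alpha<1$.

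\begin{Theorem}\label{thm_main}
Let $M_1,M_2$ be compact connected smooth manifolds of dimension $n\geq3$ whose boundaries have a nonempty open set $\Gamma$ in common. Let $g_1$ be a $C^{1,1}$ metric on $M_1$, or more generally a $C^2_*$ metric, and let $g_2$ be a $C^{1,\alpha}$ metric on $M_2$, where $0<\alpha<1$. If
\[
\Lambda_{g_1,\Gamma}=\Lambda_{g_2,\Gamma},
\]
then there is a $C^{2,\alpha}$ diffeomorphism $F:M_1\to M_2$ with $F|_\Gamma=\mathrm{Id}$ and $F^*g_2=g_1$.
\end{Theorem}

The class $C^2_*$ has a geometric meaning. It is the regularity of limits of manifolds with bounded Ricci curvature, under the injectivity radius and boundary conditions of \cite{AKKLT04}. The substitution $A=(\det g)^{1/2}g^{-1}$ gives the following statement for conductivities.

\begin{Corollary}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded smooth domain, and let $A_1\in C^{1,1}(\overline\Omega)$ and $A_2\in C^{1,\alpha}(\overline\Omega)$ be symmetric and positive definite. If the equations $\dv(A_j\nabla u)=0$ have the same Dirichlet-to-Neumann map on a nonempty open set $\Gamma\subset\p\Omega$, then $A_2=F_*A_1$ for a diffeomorphism $F$ of $\overline\Omega$ fixing $\Gamma$.
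\end{Corollary}

We also obtain stability under an a priori bound on two derivatives only. Even for smooth metrics this does not follow from uniqueness in the smooth category.

\begin{Corollary}
Let $M$ and $\Gamma$ be as above, $n\geq3$, and let $(g_k)$, $(g_k')$ be sequences of uniformly positive metrics that are bounded in $C^{1,1}(M)$. If $(\Lambda_{g_k,\Gamma}-\Lambda_{g'_k,\Gamma})(f,f')\to0$ for all $f,f'$, then $F_k^*g_k'-g_k\to0$ in $C^1(M)$ for some diffeomorphisms $F_k$ fixing $\Gamma$.
\end{Corollary}

\begin{proof}
Every subsequence has a further subsequence along which $g_k\to g$ and $g_k'\to g'$ in $C^1$. The limits are $C^{1,1}$ and have the same data, so $F^*g'=g$ with $F$ as in Theorem \ref{thm_main}. Hence $\inf_F\norm{F^*g_k'-g_k}_{C^1}\to0$.
\end{proof}

Theorem \ref{thm_main} follows from a unique continuation theorem for the metric. We write $G_j$ for the Dirichlet Green function of $\Delta_{g_j}$ and for the corresponding operator.

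\begin{Theorem}\label{thm_local}
Let $(M_j,g_j)$, $j=1,2$, be compact connected $C^{2,\alpha}$ manifolds of dimension $n\geq3$, with nonempty boundary and $C^{1,\alpha}$ metrics. Identify two interior harmonic coordinate charts with a neighborhood $\Omega$ of $0$ in $\R^n$, and assume that the first derivatives of $g_1$ are log-Lipschitz in $\Omega$. Let $D\subset\Omega$ be an open ball with $0\in\p D$. If $g_1=g_2$ in $D$ and $G_1=G_2$ in $D\times D$, then $g_1=g_2$ near $0$.
\end{Theorem}

The overall scheme is that of \cite{OA26a}, although we use no result from that paper. One reduces to a local theorem by the Green function and Poisson embedding methods of \cite{LU01,LLS20}. One then studies an operator $T$ that takes $g_1$-harmonic functions to $g_2$-harmonic functions and preserves the harmonic coordinates. If the difference $h$ of the conformal classes is small, then $T$ is localized at a small scale, and this in turn forces $h$ to be smaller. Our contribution is to prove these two implications with almost no loss.

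First, we show that $|h|\leq r^{1+\eps}$ implies localization at scale $r^{1-\eps}$, where $r$ is a suitable small function. In particular, derivatives of $h$ may be much larger than $r$. We choose $r$ so that a smoothing of $r^{-2}g_1$ is a negatively curved metric on $X=\R^n$. On $X\times X$ the pair of Laplacians $(\Delta_x,\Delta_y)$ then plays the role that $\overline\p$ has in \cite{LS24}, and the squared distance replaces the plurisubharmonic weight. The resulting existence theorem (Theorem \ref{thm_L2}) needs no complex structure. Its proof follows H\"ormander's method \cite{Ho65}, and the two main identities in it are relatives of Tr\`eves' identity \cite{Tr66} and of the Pestov identity \cite{PSU15}.

Second, we apply $T-I$ to approximate harmonic polynomials at scale $\rho\approx r$. These moments solve a system related to the conformal Killing equation \cite{DS11}. The system has no complex characteristics, a condition known to give coercive $L^p$ estimates \cite{Sm70}. Working in $L^p$ with $p$ large avoids any loss depending on the dimension, and we obtain $|h|\leq\rho^{1+\alpha/4}$. The two steps can therefore be iterated, and in the limit $h=0$.

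\begin{Remark}
The assumption on $g_1$ beyond $C^{1,\alpha}$ is used only to construct the negatively curved metric. We do not settle the case where both metrics are merely $C^{1,\alpha}$ or Lipschitz.
\end{Remark}

Section \ref{sec_transfer} constructs the operator $T$. Section \ref{sec_CH}, which can be read independently, proves the $L^2$ existence theorem. Theorem \ref{thm_local} is proved in Section \ref{sec_local}, and Theorem \ref{thm_main} in Section \ref{sec_global}.

\section{Transfer of harmonic functions}\label{sec_transfer}

We write $B(x,s)$ for Euclidean balls, $B_s=B(0,s)$, and $\norm{\,\cdot\,}_U$ for the $L^2(U)$ norm. We freely use Schauder estimates. We also use unique continuation for operators with Lipschitz leading coefficients, together with Runge approximation and H\"older propagation of smallness \cite{AKS62,ARRV09}. The following scale invariant versions will be needed.

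\begin{Lemma}\label{lem_runge}
Let $P=\dv(A\nabla\,\cdot\,)$, where $A$ is symmetric, $A=I$ outside $B_3$, and $\eps_0=\norm{A-I}_{C^1(\R^n)}$ is small. Let $x_0\in B_1$, $t=|x-x_0|$ and $k\geq k_0(n)$.
\begin{enumerate}
\item[(a)] If $Pu=0$ in $B=B(x_0,s)$, $s\leq1$, there is a solution $u_k$ in $\R^n$, linear in $u$, with
\[
\norm{(2te^{2t}/s)^{-k}(u_k-1_Bu)}_{\R^n}\leq Cs^{-2}\norm u_B.
\]
\item[(b)] If $Pu=0$ in $B(x_0,1/2)$ and $s_1<s_2<1/8$, then
\[
\norm u_{B(x_0,s_2)}\leq s_1^{-1}(Cs_2/s_1)^k\norm u_{B(x_0,s_1)}+(Cs_2)^k\norm u_{B(x_0,1/2)}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
After an affine change of variables, which alters $t$ by a factor close to $1$, we have $x_0=0$ and $A(0)=I$. Both parts come from the Carleman estimate
\begin{equation}\label{eq_AKS}
\norm{t^{-1/2}e^{\psi}f}_{\R^n}\leq C\norm{te^{\psi}Pf}_{\R^n},\qquad \psi=k(t\pm\log t).
\end{equation}
Here $f$ has compact support in $\R^n\setminus\{0\}$ for the plus sign, and in $B_{1/2}\setminus\{0\}$ for the minus sign. Since we need both signs, we recall the proof, which is of the type given in \cite{AKS62}.

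We may assume that $A$ is smooth. Let $\mu=A^{ij}x_ix_j/t^2$, $z=\log t$ and $\vartheta=\eps_0\min(t,1)$. The metric with inverse $t^2A/\mu$ has the form $dz^2+\gamma_z$ on $\R\times S^{n-1}$, with $\p_z\gamma_z=O(\vartheta)\gamma_z$. Put $v=t^{(n-2)/2}e^\psi f$, and let primes denote $z$-derivatives. Then $t^{(n+2)/2}e^\psi\mu^{-1}Pf=S_1v+S_2v+O(\vartheta)(|\nabla v|+|\psi'v|)$, where
\[
S_1=\p_z^2+\Delta_{\gamma_z}+\psi'^2-(n-2)^2/4,\qquad S_2=-2\psi'\p_z-\psi''.
\]
We have $\psi''=\psi'''=kt$, $|\psi'|\geq k/2$ and $\vartheta|\psi'|\leq2\eps_0\psi''$. Integration by parts on the cylinder gives
\[
2\langle S_1v,S_2v\rangle=\int\psi''\big[4v'^2+4\psi'^2v^2+O(\eps_0+k^{-1})(|\nabla v|^2+\psi'^2v^2)\big].
\]
Pairing $S_1v$ with $\psi''v$ gives $\int\psi''|\nabla v|^2\leq C\int\psi''\psi'^2v^2+C\norm{S_1v}^2$. Hence $\norm{(S_1+S_2)v}^2\geq c\int\psi''(|\nabla v|^2+\psi'^2v^2)$. This absorbs the $O(\vartheta)$ terms and proves \eqref{eq_AKS}.

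For (b), apply \eqref{eq_AKS} with the minus sign to $u$ cut off to $s_1/2<t<1/3$. For (a), take $\chi\in C_c^\infty(B)$ with $\chi=1$ for $t\leq3s/5$. By duality, \eqref{eq_AKS} with the plus sign and exponent $k-1$ gives a solution $w$ of $Pw=-[P,\chi]u$ in $\R^n\setminus\{0\}$ with $\norm{t^{-1}e^{-\psi}w}\leq C\norm{t^{1/2}e^{-\psi}[P,\chi]u}$. We take the solution of least norm. The singularity at $0$ is removable, and $u_k=\chi u+w$ has the required properties.
\end{proof}

Now assume the hypotheses of Theorem \ref{thm_local}. We make a linear change of coordinates, multiply both metrics by the same constant, and shrink $D$. In this way we arrange that $\overline B_3\subset\Omega$, $D=B(e_n,1)$, $g_j(0)=I$, and $\norm{g_j-I}_{C^1(B_3)}$ is small. After cutting off the coefficients outside $B_2$, Lemma \ref{lem_runge} applies to both metrics.

The next result is a quantitative extension theorem for separately harmonic functions; compare \cite{Ze82,OA26a}.

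\begin{Proposition}\label{prop_transfer}
There are $L\geq2$ and $C>0$ such that the following holds for small $\delta>0$.
\begin{enumerate}
\item[(a)] If $u\in L^2(B_{L\delta})$ is $g_1$-harmonic, there is a unique $g_2$-harmonic function $Tu$ in $B_{2\delta}$ with $Tu=u$ in $D\cap B_{2\delta}$. It satisfies $\norm{Tu}_{B_{2\delta}}\leq\delta^{-C}\norm u_{B_{L\delta}}$. The same holds with $g_1$ and $g_2$ exchanged.
\item[(b)] Let $S_\delta=\overline B_{L\delta}\setminus(D\cup B_{\delta/(8L)})$, and let $U$ be its $\kappa\delta$-neighborhood, where $\kappa\in(0,1)$ is fixed before $\delta$. If $u$ is $g_1$-harmonic in $B_{4L\delta}$ and $y\in B_\delta\setminus(D\cup B_{\delta/8})$, then $|Tu(y)|\leq\delta^{-C}\norm u_U$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $B'=B(\frac32e_n,\frac14)\subset D$. We first note, as in \cite{RS19}, that for $v$ $g_1$-harmonic in $B_1$ and $0<s<1$ there is $f\in L^2(B')$ with
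\begin{equation}\label{eq_RS}
\norm{G_1f-v}_{B_{1/2}}\leq s\norm v_{B_1},\qquad\norm f_{B'}\leq Cs^{-C}\norm v_{B_1}.
\end{equation}
Indeed, let $\psi\in L^2(B_{1/2})$, and let $\chi\in C_c^\infty(B_1)$ equal $1$ in $B_{3/4}$. Propagation of smallness for $G_1\psi$ in $B_3\setminus\overline B_{1/2}$ gives
\[
|\langle v,\psi\rangle|=|\langle[\Delta_{g_1},\chi]v,G_1\psi\rangle|\leq\norm v_{B_1}\big(s\norm\psi_{B_{1/2}}+Cs^{-C}\norm{G_1\psi}_{B'}\big),
\]
and \eqref{eq_RS} follows from the Hahn--Banach theorem.

(a) Let $\norm u_{B_{L\delta}}=1$. Lemma \ref{lem_runge}(a) and \eqref{eq_RS} give $f_k\in L^2(B')$, $k\geq k_0$, with
\[
\norm{G_1f_k-u}_{B_{2\delta}}\leq C\delta^{-2}(5/L)^k,\qquad\norm{f_k}_{B'}\leq\delta^{-C_1k}.
\]
The constants do not depend on $L$ as long as $\delta\leq1/L$. We have $G_1f_k=G_2f_k$ in $D$, and $B(\delta e_n,\delta)\subset D\cap B_{2\delta}$. Apply Lemma \ref{lem_runge}(b) to $G_2(f_{k+1}-f_k)$ with center $\delta e_n$, radii $\delta$ and $3\delta$, and exponent $(2C_1+1)k$. This gives
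\[
\norm{G_2(f_{k+1}-f_k)}_{B_{2\delta}}\leq\delta^{-3}(C/L)^k+(C\delta)^k.
\]
For $L$ large and $\delta$ small, $G_2f_k$ converges in $L^2(B_{2\delta})$ to the required function. Uniqueness follows from unique continuation.

(b) By (a), $Tu(y)=\int u\psi\,dV_{g_1}$ for some $\psi\in L^2(B_{L\delta})$ of norm at most $\delta^{-C}$. Put $k_1=G_1\psi$ and $k_2=G_2(y,\cdot)$. Since $TG_1f=G_2f$ for $f\in C_c^\infty(D\setminus\overline B_{L\delta})$, we have $k_1=k_2$ in $D\setminus\overline B_{L\delta}$. The function $k_2$ is $g_2$-harmonic in $B_{\delta/16}$. By (a) with the metrics exchanged, there is a $g_1$-harmonic function $k_3$ in $B_{\delta/(8L)}$ that agrees with $k_2$ on the part of this ball lying in $D$.

These three functions define a $g_1$-harmonic function $k$ in $M_1\setminus S_\delta$ that vanishes on $\p M_1$. Take $\chi\in C_c^\infty(U)$ equal to $1$ in the $\kappa\delta/2$-neighborhood of $S_\delta$. The $L^2$ norm of $k$ on the support of $\nabla\chi$ is at most $\delta^{-C}$. For $u=G_1f$ with $f\in C_c^\infty(B')$, Green's formula applied to $k$ and $(1-\chi)u$ gives
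\[
Tu(y)=\int kf\,dV_{g_1}=\int k\,[\Delta_{g_1},\chi]u\,dV_{g_1}.
\]
This proves (b) for such $u$. The general case follows by Runge approximation.
\end{proof}

We now magnify a neighborhood of $0$, and use a M\"obius map to make the complement of $D$ strictly convex. Fix a small $\eta>0$ and substitute
\[
x=8L\delta\,Y(z),\qquad Y(z)=\frac{z+\eta|z|^2e_n}{1+2\eta z_n+\eta^2|z|^2},\qquad z\in B_2.
\]
Since $Y/|Y|^2=z/|z|^2+\eta e_n$, the complement of $D$ is given by $z_n\leq-(\eta-4L\delta)|z|^2$. From now on we use only the new coordinates, and call them $x$ or $y$.

After division by $(8L\delta)^{n-2}$, the conductivities $(\det g_j)^{1/2}g_j^{-1}$ have the form $m_ja_j$, where $m_j$ is scalar and $\det a_j=1$. Because $Y$ is conformal, $a_j=I+O(\delta)$ and $m_j=1+O(\eta+\delta)$ in $C^{1,\alpha}$. The log-Lipschitz constant of $\nabla a_1$ is $O(\delta)$. We multiply $a_j-I$ and $m_j-1$ by a cutoff in $C_c^\infty(B_2)$ that equals $1$ in $B_1$, and define on $\R^n$
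\[
P_j=m_j^{-1}\dv(m_ja_j\nabla\,\cdot\,),\quad h=a_2-a_1,\quad\theta(x)=x_n+\tfrac\eta2|x|^2,\quad S=\{\theta\leq-\tfrac\eta4|x|^2\}.
\]
Lemma \ref{lem_runge} applies to solutions of $P_1u=0$. The functions $Y^i$ are harmonic for both metrics, so in $B_1$ we have
\[
P_j=a_j^{kl}D_{kl},\qquad D_{kl}u=\p_{kl}u-(\p_{kl}Y^i)\,\p u/\p Y^i.
\]
In particular, solutions are $C^{3,\alpha}$ there.

Let $\cH=\{u\in L^2(B_1):P_1u=0\}$ and $N=T-I$. Put $c_1=1/(32L)$, $c_0=\frac\eta{32}(100L^2)^{-2}$ and $O=B_1\cap\{\theta<-4c_0\}$. Then $\theta\leq-8c_0$ on $S_\delta$, and
\begin{equation}\label{eq_cap}
S\cap\{\theta>-8c_0\}\subset B_{c_1/4}.
\end{equation}
By Proposition \ref{prop_transfer}, $Nu$ is defined in $B_{4c_1}$ for $u\in\cH$, and
\begin{gather}
h=0\ \text{ and }\ Nu=0\ \text{ outside }S,\qquad N1=NY^i=0,\label{eq_N1}\\
P_2Nu=-h^{kl}D_{kl}u,\qquad\norm{Nu}_{C^{2,\alpha}(B_{4c_1})}\leq\delta^{-C}\norm u_{B_{1/6}},\label{eq_N2}\\
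|Nu(y)|\leq\delta^{-C}\norm u_O\quad\text{for }c_1\leq|y|\leq2c_1.\label{eq_N3}
\end{gather}
We write $N_y$ for the functional $u\mapsto Nu(y)$. It is a $C^2$ function of $y$ with values in $\cH^*$.

Finally, let $p_\nu$ run through a basis of the harmonic quadratic forms, and let $q_\nu\in\cH$ have the boundary values of $p_\nu(Y)$. Then $q_\nu=p_\nu(Y)+O(\delta)$ in $C^2$. So the quantities $h^{kl}D_{kl}q_\nu$ control the trace-free part of $h$ up to $O(\delta|h|)$. Since $\det a_1=\det a_2$, the trace of $h$ is $O(\delta|h|)$. Therefore
\begin{equation}\label{eq_hq}
|h|\leq C\max_\nu|h^{kl}D_{kl}q_\nu|\quad\text{in }B_{1/2}.
\end{equation}

\section{Cartan--Hadamard manifolds}\label{sec_CH}

Let $X$ be a smooth, complete and simply connected Riemannian manifold of dimension $n\geq3$. Let $\sigma\geq1$ be a smooth function on $X$ and put $r=e^{-\sigma}$. We write $O(r^{a-})$ for a quantity bounded by $C\sigma^Cr^a$. We assume that for a constant $\lambda\geq1$, all geodesics $\gamma$ and all $k\geq0$,
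\begin{gather}
\sec\leq-\lambda^2r^2,\qquad\Delta\sigma\geq|\nabla\sigma|^2+\lambda^2r^2,\qquad\int_\gamma r^{5/4}\,ds\leq1,\label{eq_G1}\\
\nabla^kR=O(r^{2+2k/5-}),\qquad\nabla^{k+1}\sigma=O(r^{1-}).\label{eq_G2}
\end{gather}
For $a=1,2$, let $Q_a=\mu_a^{-1}\dv(\mu_a(I+e_a)\nabla\,\cdot\,)+V_a$. Here $\mu_a$ and the symmetric endomorphism $e_a$ are $C^1$, $V_a$ is continuous, and for some $0<\eps\leq1/100$
\begin{equation}\label{eq_G3}
|e_a|+|\nabla e_a|\leq C_0r^{1+\eps},\qquad\tfrac12\leq\mu_a\leq2,\qquad|\nabla\mu_a|+|V_a|\leq C_0r.
\end{equation}
On $X\times X$, operators with index $1$ act in $x$ and those with index $2$ act in $y$. Let $d=d(x,y)$ be the distance and $\varphi=d^2/2$.

\begin{Theorem}\label{thm_L2}
Let $\lambda\geq\lambda_0(n,C_0)$, and let $\inf\sigma$ be large in terms of $\lambda$, $\eps$ and the constants above. Suppose that $Q_1\Phi=0$ on $X\times X$ and that the right side of \eqref{eq_L2} is finite. Then there is $U$ with $Q_1U=0$, $Q_2U=\Phi$ and
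\begin{equation}\label{eq_L2}
\int_{X\times X}|U|^2e^{-\varphi}\,dV\leq C\int_{X\times X}r(y)^{-2}|\Phi|^2e^{-\varphi}\,dV,\qquad C=C(n,C_0).
\end{equation}
\end{Theorem}

We may take all functions to be real. In this section $o(1)$ refers to the limit $\inf\sigma\to\infty$, and the constants $c,C$ do not depend on $\lambda$. Let $\hat r(x,y)$ be the maximum of $r$ on the geodesic from $x$ to $y$. By convexity of the distance, $|\nabla\log\hat r|=o(1)$. We identify tangent spaces along this geodesic by parallel transport, and $\perp$ denotes the component normal to it. On the product we put $\Delta=\Delta_1+\Delta_2$, $\Box=\Delta_1-\Delta_2$ and $\jd=(1+d^2)^{1/2}$. With $\beta=\eps/4$, the near and far regions are
\[
\mathcal N=\{d\leq2r(x)^{\beta-1}\},\qquad\mathcal F=\{d\geq r(x)^{\beta-1}\}.
\]
By \eqref{eq_G2}, $r=(1+o(1))r(p)$ within distance $4r(p)^{\beta-1}$ of any point $p$. In $\mathcal N$, therefore, $r$ is almost constant along the geodesic and $\lambda r\jd=o(1)$. In $\mathcal F$ we have $d\geq\frac12r(p)^{\beta-1}$ for every point $p$ of the geodesic.

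\begin{Lemma}\label{lem_dist}
Let $Z=(Z_1,Z_2)$ be a tangent vector at $(x,y)$, and put $r_1=r(x)$, $r_2=r(y)$.
\begin{enumerate}
\item[(a)] In $\mathcal N$ we have $\nabla^2\varphi(Z,Z)\geq c\,(|Z_1-Z_2|^2+\lambda^2r^2d^2|Z_1^\perp|^2)$. The tensors $\nabla^3\varphi$ and $\nabla^4\varphi$, and the difference between $\nabla^2\varphi$ and the form $|Z_1-Z_2|^2$, are $O(r^{2-})\jd^2$. Moreover, $|\Box\Box\varphi|\leq r^{2+1/10}\jd^4$.
\item[(b)] In $\mathcal F$ we have $\nabla^2\varphi(Z,Z)\geq c\sum_a\omega_a^2|Z_a^\perp|^2$, where $\omega_a^2=\hat r^{2\beta}+d\,r_a^{1+\beta}$. Moreover, $|\nabla^2\varphi|+|\nabla^3\varphi|+d^{-1}|\nabla^4\varphi|\leq C\hat r^{1/2}d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $|Z|=1$, and let $\gamma(t,s)$, $0\leq t\leq1$, be the geodesic joining the two components of $\exp(sZ)$. Put $E(s)=\varphi(\exp(sZ))$, $V=\p_t\gamma$, $J=\p_s\gamma$ and $J'=D_tJ$. The second variation formula says that $E''$ is the index form of $J$. Thus
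\begin{equation}\label{eq_index}
\nabla^2\varphi(Z,Z)=I(J,J)\geq\int_0^1\big(|J'|^2+\lambda^2r^2d^2|J^\perp|^2\big)\,dt.
\end{equation}
This gives the lower bound in (a).

In $\mathcal F$, each point $p$ of the geodesic lies on a segment of length $\frac12r(p)^{\beta-1}$ where $r\approx r(p)$. The one-dimensional Sobolev inequality on this segment gives $I(J,J)\geq c\,d\,r(p)^{1+\beta}|J^\perp(p)|^2$. We use this at $x$, at $y$, and at a point where $r(p)=\hat r$. At the last point $d\,r(p)^{1+\beta}\geq\frac12\hat r^{2\beta}$, and $|Z_a^\perp-J^\perp(p)|^2\leq I(J,J)$. This proves the lower bound in (b).

For the upper bounds, put $\Xi=\jd^2\int_0^1\sum_{k\leq2}|\nabla^kR|\,dt$. By \eqref{eq_G1} and \eqref{eq_G2}, $\Xi=O(\hat r^{2-})\jd^2$ and $\Xi\leq\hat r^{1/2}\jd$. Comparing $J$ with the affine field having the same end values gives $0\leq I(J,J)-|Z_1-Z_2|^2\leq C\Xi$. Convexity of $|J|$ gives $|J|\leq1$, and the Jacobi equation gives $|J'|\leq C(1+\Xi)\leq C\jd$. The field $W=D_sJ$ vanishes at $t=0,1$, so $I(W,J)=0$. With $*$ denoting contractions, it follows that
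\[
E'''=\int_0^1(\nabla R*J*J*J*V*V+R*J*J*J'*V)\,dt=O(\Xi).
\]
Differentiating the Jacobi equation gives $W''+R(W,V)V=f$ with $\int_0^1|f|\,dt\leq C\Xi$. Since the curvature is negative, $|W|''\geq-|f|$. Thus $|W|\leq C\Xi$ and $|W'|\leq C(\Xi+\Xi^2)$, and one more differentiation gives $E''''=O(\Xi+\Xi^2)$. These are bounds for the symmetrized derivatives of $\varphi$. The remaining parts have the form $R*\nabla\varphi$, $\nabla R*\nabla\varphi$ and $R*\nabla^2\varphi$, and are $O(\hat r^{2-})\jd$. This proves the stated bounds for $\nabla^k\varphi$.

The bound for $\Box\Box\varphi$ follows when $d\geq r^{-1/10}$. For smaller $d$, multiply the metric by the constant $r(x)^{4/5}$. The curvature and its derivatives then become $O(r^{6/5-})$, and so does $\nabla^5\varphi$ on a unit ball. In the original metric this means $\nabla^5\varphi=O(r^{12/5-})$. Both $\Delta_1\varphi$ and $\Delta_2\varphi$ equal $n-\frac13\mathrm{Ric}(V,V)+O(d^3)$, so $\Box\Box\varphi=0$ on the diagonal. Hence $\Box\Box\varphi=O(r^{12/5-})d$.
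\end{proof}

For the rest of this section, $\norm{\,\cdot\,}$ is the norm of $L^2(X\times X,e^\varphi dV)$. We put $Q^\dagger=e^{-\varphi}Qe^\varphi$, so that $\Delta_a^\dagger$ is the adjoint of $\Delta_a$. For $\psi=(\psi_1,\psi_2)$ let
\[
\cD\psi=(Q_1\psi_1+Q_2\psi_2,\ Q_2^\dagger\psi_1-Q_1^\dagger\psi_2),\qquad|\psi|_2=|\nabla^2\psi|+\jd|\nabla\psi|+\jd^2|\psi|.
\]
Let $\cD_0$ be the same operator with $\Delta_a$ in place of $Q_a$.

\begin{Lemma}\label{lem_elem}
Let $\omega>0$ satisfy $|\nabla\log\omega|\leq10$.
\begin{enumerate}
\item[(a)] $\norm{\omega|\psi|_2}\leq C\norm{\omega\cD\psi}+C\norm{\omega\jd^2\psi}$. The same holds for $\cD_0$, and for $\Delta^\dagger$ acting on scalar functions.
\item[(b)] If $w$ is compactly supported in $\{d\geq C_1\}$, where $C_1$ is large, then for $a=1,2$
\[
\norm{\omega\,d\,w}\leq C\norm{\omega\nabla_a^\perp w}+C\norm{\omega d^{-1}\Delta_a^\dagger w}.
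\]
\end{enumerate}
\end{Lemma}

\begin{proof}
The operators in (a) are elliptic. We sum interior estimates over balls of radius $\jd^{-1}$, on which $\varphi$ has bounded oscillation.

For (b), let $f=e^\varphi w$ and $\nu=\nabla_ad$. Integrating $(\Delta_af)(\p_\nu f)\,d^{-1}\omega^2e^{-\varphi}$ by parts gives
\[
\int\big(|\p_\nu f|^2-|\nabla_a^\perp f|^2+O(d^{-1})|\nabla_af|^2\big)\omega^2e^{-\varphi}=2\int d^{-1}(\Delta_af)(\p_\nu f)\,\omega^2e^{-\varphi}.
\]
The divergence theorem for the field $d\,f^2\omega^2e^{-\varphi}\nu$ gives
\[
\int(d^2+O(d))f^2\omega^2e^{-\varphi}=2\int d\,f\,(\p_\nu f)\,\omega^2e^{-\varphi}.
\]
Since $\nabla_a^\perp f=e^\varphi\nabla_a^\perp w$, the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_L2}]
The main task is to prove that
\begin{equation}\label{eq_basic}
\norm{\hat r\psi}\leq C\norm{\cD\psi},\qquad\psi\in C_c^\infty(X\times X,\R^2).
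\end{equation}

\textbf{Step 1. Identities:}
The following formulas hold on any Riemannian product and for any smooth $\varphi$. Let $F_b=\Delta_b\varphi+|\nabla_b\varphi|^2$, so that $\Delta_b^\dagger=\Delta_b+2\nabla_b\varphi\cdot\nabla_b+F_b$. Let $i$ and $j$ run through orthonormal frames of the factors $a$ and $b$, respectively. The Bochner formula gives
\begin{equation}\label{eq_comm}
[\Delta_b^\dagger,\Delta_a]w=-4e^{-\varphi}\nabla_j(e^\varphi\varphi_{ij}w_i)+2(\Delta_b\varphi)_iw_i-2(\Delta_a\varphi)_jw_j-(\Delta_aF_b)w.
\end{equation}
Here the Ricci term from the Bochner formula has cancelled against the one in $\nabla_j\varphi_{ij}=(\Delta_b\varphi)_i+\delta_{ab}\mathrm{Ric}(\nabla\varphi)_i$. Expanding the squares, and putting $Z=(\nabla_1\psi_1,\nabla_2\psi_2)$, we obtain
\begin{equation}\label{eq_id}
\begin{split}
\norm{\cD_0\psi}^2&=\sum_{a,b}\norm{\Delta_b^\dagger\psi_a}^2+\sum_{a,b}\langle[\Delta_b^\dagger,\Delta_a]\psi_a,\psi_b\rangle\\
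&=\sum_{a,b}\norm{\Delta_b^\dagger\psi_a}^2+\int\Big[4\nabla^2\varphi(Z,Z)-\sum_{a,b}(\Delta_aF_b)\psi_a\psi_b\\
&\hspace{6em}+2\sum_{a\neq b}(\nabla_a\Delta_b\varphi\cdot\nabla_a\psi_a-\nabla_b\Delta_a\varphi\cdot\nabla_b\psi_a)\psi_b\Big]e^\varphi.
\end{split}
\end{equation}
The last sum vanishes when $\psi_2=\pm\psi_1$.

For our weight, $|\nabla_1\varphi|^2=|\nabla_2\varphi|^2=2\varphi$. The choice $\psi=(w,-w)$ therefore gives
\begin{equation}\label{eq_w}
\norm{\Box w}^2=\norm{\Box^\dagger w}^2+\int\big[4\nabla^2\varphi(Z_w,Z_w)-(\Box\Box\varphi)w^2\big]e^\varphi,\qquad Z_w=(\nabla_1w,-\nabla_2w).
\end{equation}
Using the weight $-\varphi$ and $\psi=(f,f)$ with $f=e^\varphi u$, we also get
\begin{equation}\label{eq_u}
\norm{\Delta u}^2=\norm{\Delta^\dagger u}^2+\int\big[4\nabla^2\varphi(\nabla f,\nabla f)+(4\Delta\varphi-\Delta\Delta\varphi)f^2\big]e^{-\varphi}.
\end{equation}

\textbf{Step 2. The near region:}
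Let $\psi$ be supported in $\mathcal N$, and write $\psi=(u+w,u-w)$. Then $\cD_0\psi=(\Delta u+\Box w,\ \Delta^\dagger w-\Box^\dagger u)$, so
\[
\norm{\cD_0\psi}^2=\norm{\Delta u}^2+\norm{\Box w}^2+\norm{\Delta^\dagger w}^2+\norm{\Box^\dagger u}^2+2\langle[\Delta^\dagger,\Box]w,u\rangle.
\]
We compute this commutator from \eqref{eq_comm}. The mixed second derivatives cancel, and $\nabla^2\varphi(\nabla\varphi,\cdot)=2\nabla\varphi$. By Lemma \ref{lem_dist}(a),
\[
[\Delta^\dagger,\Box]w=-4\Box^\dagger w+O(r^{2-})\jd^2|w|_2=-4\Box^\dagger w+o(1)\,r\jd|w|_2.
\]
We use $8\norm{\Box^\dagger w}\norm u\leq\frac45\norm{\Box^\dagger w}^2+20\norm u^2$, together with \eqref{eq_w} and the bound for $\Box\Box\varphi$. This gives
\begin{equation}\label{eq_near1}
\norm{\cD_0\psi}^2\geq\norm{\Delta u}^2-20\norm u^2+\mathcal W-o(1)\big(\norm{r|\psi|_2}^2+\norm{\jd u}^2\big),
\end{equation}
where $\mathcal W=\frac15\norm{\Box^\dagger w}^2+\norm{\Delta^\dagger w}^2+4\int\nabla^2\varphi(Z_w,Z_w)e^\varphi$.

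In \eqref{eq_u} we have $4\Delta\varphi-\Delta\Delta\varphi=8n+o(1)\geq23$, since $n\geq3$. We also have $\nabla^2\varphi\geq\nabla d\otimes\nabla d$, and the divergence theorem gives $\int(2d^2-\Delta\varphi)f^2e^{-\varphi}=2\int d\,f\,(\nabla d\cdot\nabla f)\,e^{-\varphi}$. Hence
\begin{equation}\label{eq_near2}
\norm{\Delta u}^2-20\norm u^2\geq c\norm{\jd u}^2.
\end{equation}

Next consider the vector field on $X\times X$ whose two components are $\nabla\sigma(x)$ and its parallel translate to $y$. It annihilates $\varphi$. In $\mathcal N$ its divergence is
\[
\Delta\sigma(x)+O(r^{3-})d\geq|\nabla\sigma|^2+\tfrac12\lambda^2r^2.
\]
Integrating this against $w^2e^\varphi$ gives $\norm{\lambda rw}^2\leq2\norm{\nabla_1w+\nabla_2w}^2\leq C\mathcal W$. Lemma \ref{lem_dist}(a) also gives $\norm{\lambda rd\,\nabla_1^\perp w}^2\leq C\mathcal W$.

We apply Lemma \ref{lem_elem}(b) with $\omega=\lambda r\jd$ to $w$ cut off to $\{d\geq C_1\}$, noting that $2\Delta_1^\dagger=\Delta^\dagger+\Box^\dagger$. The cutoff errors lie in $\{d\leq2C_1\}$, and interior estimates bound them by $C\norm{\lambda rw}+C\norm{\Delta^\dagger w}$. Thus $\norm{\lambda r\jd^2w}^2\leq C\mathcal W$.

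Combining this with \eqref{eq_near1}, \eqref{eq_near2} and Lemma \ref{lem_elem}(a), we get $\lambda\norm{r|\psi|_2}\leq C\norm{\cD_0\psi}$. By \eqref{eq_G3}, $|(\cD-\cD_0)\psi|\leq Cr|\psi|_2$. So for $\lambda\geq\lambda_0$,
\begin{equation}\label{eq_near}
\norm{r|\psi|_2}\leq C\norm{\cD\psi}.
\end{equation}

\textbf{Step 3. The far region:}
Let $\psi$ be supported in $\mathcal F\cap\{d_0\leq d\leq4d_0\}$. Here $e_a$ cannot be treated as an error term, so we include it in the metric. Mollifying at scale $1/d_0$ gives $e_a'$ with
\[
|e_a'-e_a|\leq Cr^{1+\eps}/d_0,\qquad|\nabla^ke_a'|\leq Cr^{1+\eps}d_0^{k-1},\quad k=1,2,3.
\]
Give the factor $a$ the metric whose inverse is $I+e_a'$. Denote the corresponding objects by $\Delta_a'$, $F_a'$ and $\cD_0'$. We apply \eqref{eq_id} on this product, keeping $\varphi$ unchanged.

The Hessian of $\varphi$ changes only in the diagonal blocks, and in block $a$ it changes by $O(r_a^{1+\eps}d_0)$. Lemma \ref{lem_dist}(b) gives
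\[
|\Delta_a'F_a'|\leq C(r_a^{1+\eps}d_0+\hat r^{1/2})d_0^2,\qquad|\Delta_a'F_b'|+d_0|\nabla_a\Delta_b'\varphi|\leq C\hat r^{1/2}d_0^2\quad(a\neq b).
\]
In the second bound we used that derivatives in the factor $a$ do not fall on $e_b'$. Both $r_a^{1+\eps}d_0$ and $\hat r^{1/2}$ are $o(\omega_a^2)$. It follows that
\[
\norm{\cD_0'\psi}^2\geq c\sum_{a,b}\norm{\Delta_b'^\dagger\psi_a}^2+c\sum_a\norm{\omega_a\nabla_a^\perp\psi_a}^2-o(1)\sum_a\norm{\omega_ad^{-1}|\psi_a|_2}^2.
\]
Apply Lemma \ref{lem_elem}(b) to $\psi_a$ with $\omega=\omega_a$, and the scalar form of (a) with $\omega=\omega_a/d\leq1$. Since $|(\Delta_b'^\dagger-\Delta_b^\dagger)\psi_a|=o(1)|\psi_a|_2$, we obtain $\norm{\omega_ad^{-1}|\psi_a|_2}\leq C\norm{\cD_0'\psi}$. Finally, $\omega_a\geq\hat r^\beta$ and $|(\cD-\cD_0')\psi|\leq C\hat rd^{-1}|\psi|_2$. Therefore
\begin{equation}\label{eq_far}
\norm{\hat r^\beta d^{-1}|\psi|_2}\leq C\norm{\cD\psi}.
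\end{equation}

\textbf{Step 4. Patching:}
Let $\omega=\hat r^\beta/(d+\hat r^{\beta-1})$. Both \eqref{eq_near} and \eqref{eq_far} imply $\norm{\omega|\psi|_2}\leq C\norm{\cD\psi}$. Take a quadratic partition of unity adapted to $\mathcal N$ and to the dyadic shells of $\mathcal F$, built from functions of $\log d$ and $\log(d\,r(x)^{1-\beta})$. Its first two derivatives are $O(\hat r^{1/2})$ and are supported in $\mathcal F$. The commutators are thus $O(\hat r^{1/2}d^{-1})|\psi|_2=o(\omega)|\psi|_2$, and the estimate holds for all $\psi\in C_c^\infty$. Since $\omega\jd\geq\hat r/2$, this proves \eqref{eq_basic}.

\textbf{Step 5. Duality:}
The estimate \eqref{eq_basic} extends to all $\psi$ with $\norm\psi+\norm{\cD\psi}<\infty$. Indeed, $\mu_1\mu_2\cD$ is an elliptic system in divergence form with $C^1$ leading coefficients, so $\psi\in H^2_{\mathrm{loc}}$ by the Friedrichs lemma. Lemma \ref{lem_elem}(a) gives $\norm{\jd^{-1}\nabla\psi}<\infty$. If we cut off at distance $j$ from a fixed point, the commutator is $O(j^{-1})(|\nabla\psi|+\jd|\psi|)$ on a set where $d\leq Cj$. It tends to zero as $j\to\infty$.

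In $L^2(e^{-\varphi}\mu_1\mu_2\,dV)$ consider the maximal operators $A_0U=(Q_1U,Q_2U)$ and $A_1f=Q_2f_1-Q_1f_2$. Then $A_1A_0=0$, and $(A_0^*f,A_1f)=e^\varphi\cD(e^{-\varphi}f)$. The vector $(0,\Phi)$ lies in $\ker A_1$, and $A_0^*$ vanishes on $(\ker A_1)^\perp$. Let $f\in\mathrm{Dom}\,A_0^*$, and apply \eqref{eq_basic} to $e^{-\varphi}$ times its projection onto $\ker A_1$. In the norms of this space we get
\[
|\langle(0,\Phi),f\rangle|\leq C\norm{\Phi/\hat r}\,\norm{A_0^*f}.
\]
The Riesz representation theorem gives $U$ with $A_0U=(0,\Phi)$ and \eqref{eq_L2}.
\end{proof}

\section{The local case}\label{sec_local}

We return to the notation at the end of Section \ref{sec_transfer} and put $\eps=\alpha/100$. We will choose $\lambda$ large, then a constant $\sigma_0$ large, and finally $\delta$ small. There is also a large parameter $\tau$. Constants never depend on $\delta$ or $\tau$.

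For $t<-c_0$ let $\Sigma(t)=\exp(-1/(t+c_0))$. This function is convex, and $\Sigma'=\Sigma\log^2\Sigma$. Fix a smooth nondecreasing function $b$ with $b(s)=s$ for $s\leq1$ and $b(s)=2$ for $s\geq3$. Define $\Sigma_\tau$ by requiring $\Sigma_\tau=\Sigma$ where $\Sigma'\leq\tau$, and
\[
\Sigma_\tau'=\tau b(\Sigma'/\tau)\quad\text{for }t<-c_0,\qquad\Sigma_\tau'=2\tau\quad\text{for }t\geq-c_0.
\]
Then $\Sigma_\tau$ is smooth, increasing and convex, and $|\Sigma_\tau^{(k)}|\leq C_k\Sigma_\tau^2$. With $x_*=-e_n/\eta$, put
\[
\sigma=\sigma_\tau=\sigma_0+\lambda^2|x-x_*|^2+\Sigma_\tau(\theta(x)),\qquad r=e^{-\sigma}.
\]
Thus $\sigma$ is an increasing function of $\theta=\frac\eta2|x-x_*|^2-\frac1{2\eta}$. We have $|\p^k\sigma|\leq C_k\sigma^{C_k}$ uniformly in $\sigma_0$, and $\sigma\leq C\tau$ in $B_3$. For $\tau'=(1+\eps)\tau$,
\begin{equation}\label{eq_step}
\sigma_{\tau'}\leq(1+\eps)\sigma_\tau,\qquad\sigma_{\tau'}=\sigma_\tau\ \text{ unless }\ \Sigma_\tau(\theta)\geq\tau/\log^2\tau.
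\end{equation}
We will prove by induction the statement
\begin{equation}\label{eq_H}
|h|\leq e^{-(1+\eps)\sigma_\tau}\quad\text{in }\R^n.\tag{$H_\tau$}
\end{equation}
Since $h=O(\delta)$ is supported in $B_2$, it holds for $\tau_0=c\log(1/\delta)$. From now on $\tau\geq\tau_0$. In particular $\tau$ is as large as we wish, and $\delta^{-1}\leq e^{C\tau}$.

\begin{Lemma}\label{lem_metric}
Assume \eqref{eq_H}. There is a smooth metric $\bar g$ on $\R^n$, uniformly close to $I$, such that Theorem \ref{thm_L2} applies to $X=(\R^n,r^{-2}\bar g)$ and $Q_j=r^{(n+2)/2}P_jr^{-(n-2)/2}$.
\end{Lemma}

\begin{proof}
Let $g^{(j)}$ be $a_1^{-1}$ mollified at scale $e^{-3j/5}$ with an even kernel. Put $\bar g=\sum_j\chi(\sigma-j)g^{(j)}$, where the functions $\chi(\cdot-j)$ form a partition of unity on $\R$. Then $\bar g=I$ outside $B_3$. The log-Lipschitz bound for $\nabla a_1$ gives
\begin{gather*}
\bar g-a_1^{-1}=O(r^{6/5-}),\qquad\p(\bar g-a_1^{-1})=O(r^{3/5-}),\\
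|\p\bar g|\leq C\delta,\qquad|\p^2\bar g|\leq C\delta\sigma,\qquad\p^{2+k}\bar g=O(r^{-3k/5-}).
\end{gather*}
These bounds imply \eqref{eq_G2}.

The $\bar g$-Hessian of $\sigma$ is at least $(\lambda^2+\frac\eta2\Sigma_\tau')\bar g$. By convexity of $\Sigma_\tau$ we have $\sigma\leq C(1+\Sigma_\tau')$ in $B_3$. For a two-plane $\Pi$, the conformal change formula therefore gives
\[
r^{-2}\sec_X(\Pi)\leq\sec_{\bar g}(\Pi)-\mathrm{tr}_\Pi\nabla_{\bar g}^2\sigma\leq C\delta\sigma1_{B_3}-2\lambda^2-\eta\Sigma_\tau'\leq-\lambda^2
\]
if $\delta$ is small. The second condition in \eqref{eq_G1} follows from $\Delta_X\sigma=r^2(\Delta_{\bar g}\sigma+(n-2)|\nabla\sigma|_{\bar g}^2)$.

For the third condition, note that $d(x_*,x)\leq2|x-x_*|/r(x)$, so $r^{11/10}\leq(1+d(x_*,\cdot))^{-1}$. Geodesics in $X$ minimize length. Hence $d(x_*,\gamma(s))\geq|s|/2$ if $\gamma$ has unit speed and $\gamma(0)$ is its point closest to $x_*$. It follows that $\int_\gamma r^{5/4}\,ds\leq C\sup r^{1/20}\leq1$.

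Finally, $Q_j$ has the required form with $\mu_j=m_j(\det\bar g)^{-1/2}$, $I+e_j=a_j\bar g$ and $V_j=O(r^{2-})$. Interpolating between \eqref{eq_H} and the $C^{1,\alpha}$ bound on balls of radius $r^{1/2}$ gives $|\p h|\leq Cr^{\alpha/2}$. A unit derivative on $X$ carries a factor $r$, so \eqref{eq_G3} holds with $C_0=C_0(n)$.
\end{proof}

We can now show that $N$ is localized at a scale close to $r$.

\begin{Proposition}\label{prop_loc}
Assume \eqref{eq_H}. If $y_0\in B_{c_1/2}$ and $\sigma(y_0)\geq\sqrt\tau$, then for all $u\in\cH$
\[
|Nu(y_0)|+|\nabla Nu(y_0)|\leq e^{C\tau}\norm u_{B(y_0,r(y_0)^{1-\eps})}+e^{-\tau^4}\norm u_{B_1}.
\]
\end{Proposition}

\begin{proof}
Put $r_0=r(y_0)$, $\mu=r_0^{-1+\eps/2}$ and $[u]=\norm{e^{-\mu^2|x-y_0|^2}u}_{\R^n}$. We have $r\approx r_0$ in $B(y_0,r_0^{\eps/4})$, and $r\leq r_0$ outside a fixed ball. Therefore $d(x,y_0)\geq3\mu|x-y_0|$ for all $x$.

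Suppose first that $P_1u=0$ in $\R^n$ and $[u]<\infty$. Let $\psi\in C_c^\infty(B(y_0,r_0))$ have $L^2$ norm $1$, and apply Theorem \ref{thm_L2} to
\[
\Phi=r(x)^{(n-2)/2}u(x)\,r(y)^{(n+2)/2}\psi(y).
\]
Since $r(x)^{-1}\leq r(y)^{-1}e^{d(x,y)}$, the right side of \eqref{eq_L2} is at most $e^{C\tau}[u]^2$. The function $V=(r(x)r(y))^{-(n-2)/2}U$ solves
\[
P_1^xV=0,\qquad P_2^yV=u(x)\psi(y),
\]
and it is an $H^2_{\mathrm{loc}}$ function of $y$ with values in $\cH$. Let $\chi\in C_c^\infty(B_{2c_1})$ equal $1$ in $B_{c_1}$. Green's formula in $y$ and \eqref{eq_N2} give
\[
\int\psi\,Nu\,m_2\,dy=-\int\chi\,h^{kl}D^x_{kl}V\big|_{x=y}\,m_2\,dy-\int N_y\big([P_2,\chi]V(\cdot,y)\big)\,m_2\,dy.
\]
By interior estimates, the first term is bounded by $e^{C\tau}$ times the $L^2$ norm of $V$ on $\{y\in B_1,\ |x-y|<r(y)\}$. In the second term only points $y\in S$ with $c_1\leq|y|\leq2c_1$ contribute. By \eqref{eq_cap}, \eqref{eq_N3} and the Caccioppoli inequality, it is bounded by $\delta^{-C}\norm V_{O\times O}$.

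The distance $d$ is bounded on both of these sets. For the second one, this is because $O$ is convex and $\sigma$ is bounded on $O$ independently of $\tau$. Thus \eqref{eq_L2} gives $\norm{Nu}_{B(y_0,r_0)}\leq e^{C\tau}[u]$. Interior estimates for \eqref{eq_N2} then give
\begin{equation}\label{eq_gauss}
|Nu(y_0)|+|\nabla Nu(y_0)|\leq e^{C\tau}[u].
\end{equation}

Now let $u\in\cH$ have norm $1$. Let $u_k$ be given by Lemma \ref{lem_runge}(a) with $B=B(y_0,9/10)$ and $k=\tau^5$. Since $\mu\gg k^2$, both $\norm{u_k-u}_{B_{1/6}}$ and $[u_k-1_Bu]$ are at most $Ce^{-ck}$. Outside $B(y_0,r_0^{1-\eps})$ the Gaussian is at most $\exp(-r_0^{-\eps})\leq e^{-k}$. We apply \eqref{eq_gauss} to $u_k$ and \eqref{eq_N2} to $u-u_k$.
\end{proof}

The factor $e^{C\tau}$ in Proposition \ref{prop_loc} is large. The next result removes it, using that $Nu$ vanishes outside $S$.

\begin{Proposition}\label{prop_mom}
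Let $t_0\geq-2c_0$, $\Omega_0=B_{c_1/2}\cap\{\theta>t_0\}$, and $\tau/(2\log^2\tau)\leq\log(1/\rho)\leq C\tau$. Suppose that $|h|\leq\rho$ in $\Omega_0$, and that for $y\in\Omega_0$ and $u\in\cH$
\begin{equation}\label{eq_loc}
|Nu(y)|+|\nabla Nu(y)|\leq e^{C\tau}\norm u_{B(y,\rho^{1+\eps})}+e^{-\tau^4}\norm u_{B_1}.
\end{equation}
Then for all $q\in\cH$,
\[
\norm{\nabla Nq}_{L^{n/\eps}(\Omega_0\cap\{\theta>t_0+\tau^{-2}\})}\leq\rho^{2-\eps}\norm q_{B_1}.
\]
\end{Proposition}

\begin{proof}
Let $K=\lceil\log^3\tau\rceil$. In this proof functions are complex valued, and $\lesssim$ and $O(\cdot)$ allow a factor $CK^C$. For any fixed $C$ and large $\tau$,
\begin{equation}\label{eq_scales}
K^C\ll\tau^{1/4}\ll1/\rho,\qquad e^{C\tau}\rho^{\eps K/2}\leq\rho^{10}.
\end{equation}
Let $\cP_k$ be the space of homogeneous harmonic polynomials of degree $k$, and let $\cP=\bigoplus_{k\leq K}\cP_k$. We write $|p|$ for the $L^2(S^{n-1})$ norm. For $p\in\cP$, any fixed number of derivatives of $p$ are $O(|p|)$ in $B_{1+10/K}$.

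Let $\Theta$ be $a_1^{-1/2}$ mollified at scale $\rho$. For $y\in\Omega_0$ we use the variable $v=\Theta(y)(x-y)/\rho$. In $\{|v|<2\}$, the coefficients of $\rho^2P_1-\Delta_v$ are bounded by $C\rho$. Let $|u|_y$ be the $H^2$ norm of $u$ in $\{|v|<1\}$, computed in the variable $v$. Let $\cH_y$ be the space of solutions of $P_1u=0$ in this set, with this norm. We write $p_y(x)=p(v)$.

\textbf{Step 1. Local functionals:}
Let $\mathcal R_y$ be the operator in Lemma \ref{lem_runge}(a) for the ball $B=B(y,\rho/2)$ and $k=\tau^2$. Then
\[
\norm{\mathcal R_yu-u}_{B(y,\rho/100)}\leq e^{-\tau^2}\norm u_B,\qquad\norm{\mathcal R_yu}_{B_1}\leq e^{C\tau^3}\norm u_B.
\]
Let $\ell$ be one of the functionals $N_y$, $\rho\p_iN_y$, and put $\ell'=\ell\circ\mathcal R_y\in\cH_y^*$. By \eqref{eq_loc},
\begin{equation}\label{eq_lflat}
|\ell'(u)|\leq e^{C\tau}\norm u_{B(y,\rho^{1+\eps})}+\rho^{10}|u|_y.
\end{equation}
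Also by \eqref{eq_loc}, for $U\in\cH$ and $u\in\cH_y$ with $\norm U_{B_1}\leq e^{C\tau^3}$ and $|u|_y\leq e^{C\tau}$,
\begin{equation}\label{eq_cons}
\norm{U-u}_{B(y,\rho^{1+\eps})}\leq e^{-\tau^2/2}\quad\Longrightarrow\quad|\ell(U)-\ell'(u)|\leq\rho^{10}.
\end{equation}

Suppose that for each $p\in\cP$ we have chosen $\hat p\in\cH_y$ with $|\hat p-p_y|_y\lesssim\rho|p|$. We claim that
\begin{equation}\label{eq_trunc}
\norm{\ell'}\lesssim1+\sup_{|p|\leq1}|\ell'(\hat p)|,\qquad|\ell'(\hat p)|\lesssim\rho(1+\norm{\ell'})|p|\quad\text{for }p\in\cP_{K-1}\oplus\cP_K.
\end{equation}
To see this, let $s=K-\frac32+\frac n2$ and $|f|_*=\sum_{j\leq2}\norm{|v|^{j-s}\nabla_v^jf}_{L^2(|v|<1)}$. The Laplacian, as a map from this space to $|v|^{s-2}L^2$, has a right inverse of norm $O(1)$. This follows from the Mellin transform and spherical harmonics, since one divides by $(z-k)(z+k+n-2)$ on the line $\mathrm{Re}\,z=K-\frac32$.

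Let $f\in H^2$ be $\Delta_v$-harmonic and contain only degrees $\geq K-1$. Then $|f|_*\lesssim|f|_y$, and a Neumann series gives $f'\in\cH_y$ with $|f'-f|_*\lesssim\rho|f|_y$. By \eqref{eq_scales} and \eqref{eq_lflat}, $|\ell'(f')|\leq\rho^9|f|_y$. Taking $f=p$ proves the second part of \eqref{eq_trunc}.

If $u\in\cH_y$ and $|u|_y=1$, then $u$ is within $C\rho$ of the $\Delta_v$-harmonic function with the same boundary values. We write the latter as $p+f$, where $p\in\cP$ and $f$ contains only degrees $>K$. Then $u-\hat p-f'\in\cH_y$ has norm $O(\rho)$. Absorbing the resulting term $O(\rho)\norm{\ell'}$ proves the first part.

\textbf{Step 2. The moments:}
Take a partition of unity $\chi_\nu$ subordinate to balls $B(y_\nu,\rho/K)$ with bounded overlap. Let $\Pi_\nu F$ be the solution of $P_1u=0$ in $\{|\Theta(y_\nu)(x-y_\nu)|<(1+3/K)\rho\}$ with the boundary values of $F$. Define
\[
\hat p_y=\sum_\nu\chi_\nu(y)\Pi_\nu p_y\in\cH_y,\qquad\tilde p_y=\sum_\nu\chi_\nu(y)\mathcal R_{y_\nu}\Pi_\nu p_y\in\cH,\qquad\sa(y;p)=N_y\tilde p_y.
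\]
Thus $\sa$ is a $C^2$ function on $\Omega_0$ with values in $\cP^*$, and it vanishes outside $S$. By \eqref{eq_cons}, applying $\ell$ to $\tilde p_y$ is the same as applying $\ell'$ to $\hat p_y$, up to an error $\rho^{10}$. This also holds for their first two $y$-derivatives.

Let $|p|\leq1$, and put $p^i=\Theta_{ij}(y)\p_jp$ and $p^{ij}=(p^i)^j$. Direct differentiation gives $\rho\p_{y_i}p_y=-(p^i)_y+O(\rho)$ and $\rho^2\p_{y_iy_j}p_y=(p^{ij})_y+O(\rho)$. The operator $\Pi_\nu$ is bounded on the scaled $H^2$ space, and it changes harmonic polynomials in $v$ by $O(\rho)$. Hence $\hat p_y-p_y$ and its first two derivatives with respect to $y/\rho$ are $O(\rho)$. Also $a_2^{ij}p^{ij}=\Delta p+O(\rho)=O(\rho)$, because $|h|\leq\rho$. Therefore, in the norm $|\cdot|_y$,
\begin{equation}\label{eq_phat}
\hat p_y=p_y+O(\rho),\qquad\rho\p_{y_i}\hat p_y=-\widehat{(p^i)}_y+O(\rho),\qquad\rho^2P_2^y\hat p_y=O(\rho).
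\end{equation}

Let $\mathsf m(y)=1+\sum_\ell\norm{\ell'}$, so that $\mathsf m\leq e^{C\tau}$. The product rule gives
\begin{equation}\label{eq_da}
(\rho\p_iN_y)\tilde p_y=\rho(\p_i\sa)(p)+\sa(p^i)+O(\rho\,\mathsf m).
\end{equation}
By the first part of \eqref{eq_trunc}, $\mathsf m\lesssim1+|\sa|+\rho|\nabla\sa|$. Differentiating twice gives
\[
\rho^2P_2\sa(p)=\rho^2(P_2N)_y\tilde p_y+2a_2^{ij}(\rho\p_iN_y)(\rho\p_{y_j}\tilde p_y)+N_y(\rho^2P_2^y\tilde p_y).
\]
The first term is $O(\rho)$ by \eqref{eq_N2} and interior estimates. The third is $O(\rho\,\mathsf m)$. By \eqref{eq_phat} and \eqref{eq_da}, the second is $-2\rho a_2^{ij}(\p_i\sa)(p^j)+O(\rho\,\mathsf m)$. Thus
\begin{equation}\label{eq_sys0}
\rho P_2\sa(p)+2a_2^{ij}(\p_i\sa)(p^j)=O(\mathsf m).
\end{equation}
For $p\in\cP_K$, \eqref{eq_da} and the second part of \eqref{eq_trunc} give the additional bound $(\nabla\sa)(p)=O(\mathsf m)$.

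Let $\mathcal Z$ be the set of vectors $\zeta=e+ie'$ with $e,e'\in\R^n$ orthonormal, equipped with its invariant probability measure. Put $\sa_k(y,\zeta)=\sa(y;(\zeta\cdot v)^k)$ for $0\leq k\leq K$, and $\sa_k=0$ otherwise. By Schur's lemma, the norm of $\cP^*$ is equivalent, up to factors $K^C$, to $(\sum_k\int_{\mathcal Z}|\sa_k|^2)^{1/2}$ and to $\sup_{k,\zeta}|\sa_k|$. We use the first of these. The last two bounds can now be written as
\begin{equation}\label{eq_sys}
|\cL\sa|\lesssim1+|\sa|+\rho|\nabla\sa|,
\end{equation}
where
\[
(\cL\sa)_k=\rho\,a_2^{ij}\p_{ij}\sa_k+2k\,\zeta\cdot a_2^{1/2}\nabla\sa_{k-1},\qquad0\leq k\leq K+1.
\]

\textbf{Step 3. The symbol:}
Freeze $a_2$ and normalize it to $I$ by a linear change of variables. Call the resulting operator $\cL_0$. Its symbol at $\xi\in\C^n$ is $\cL_0(\xi)=\rho\,\xi\cdot\xi+2(\zeta\cdot\xi)\mathsf S$, where $(\mathsf S\sa)_k=k\sa_{k-1}$. On finitely supported sequences $[\mathsf S^*,\mathsf S]=2k+1\geq1$. Hence
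\[
|\cL_0(\xi)\sa|^2\geq4\sum_k\int_{\mathcal Z}|\zeta\cdot\xi|^2|\sa_k|^2.
\]
The set $\{\zeta:|\zeta\cdot\xi|\leq t|\xi|\}$ has measure at most $Ct^c$ for $\xi\neq0$, by the Remez inequality for trigonometric polynomials in the Euler angles. Taking $t=K^{-C}$ and using $\sup|\sa_k|\lesssim|\sa|$, we get $|\xi||\sa|\lesssim|\cL_0(\xi)\sa|$. The triangle inequality then gives the same bound for $\rho|\xi\cdot\xi||\sa|$. Thus
\[
(|\xi|+\rho|\xi|^2)|\sa|\lesssim|\cL_0(\xi)\sa|\qquad\text{if }|\mathrm{Re}\,\xi|\leq1/\rho.
\]
The derivatives of $\cL_0(\xi)$ of order $j$ are $O((|\xi|+\rho|\xi|^2)|\xi|^{-j})$. We apply Mikhlin's multiplier theorem to the left inverse $(\cL_0^*\cL_0)^{-1}\cL_0^*$. For real $\xi_0$ with $1\leq|\xi_0|\leq1/\rho$, and compactly supported $\mathsf b$ with values in $\cP^*$, this gives
\begin{equation}\label{eq_mikhlin}
\norm{e^{\xi_0\cdot y}(|\xi_0||\mathsf b|+|\nabla\mathsf b|+\rho|\nabla^2\mathsf b|)}_{L^{n/\eps}}\lesssim\norm{e^{\xi_0\cdot y}\cL_0\mathsf b}_{L^{n/\eps}}.
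\end{equation}

\textbf{Step 4. The Carleman estimate:}
Let $t=\theta-t_0$ and $W=t^{\sqrt\tau}$. In $\Omega_0$ we have $t\leq1$ and $|\nabla t|\approx1$. Cover $\Omega_0\cap\{t\geq\rho^{1/2}\}$ by balls of radius $t\tau^{-1/4}$ with bounded overlap. On each ball, $W$ is comparable to a multiple of $e^{\xi_0\cdot y}$, where $|\xi_0|\approx\sqrt\tau/t\ll1/\rho$.

We sum \eqref{eq_mikhlin} over a subordinate partition of unity. The errors from the cutoffs and from freezing $a_2$ are $O(\tau^{-1/4})$ times the left side, and they are absorbed by \eqref{eq_scales}. So for $\mathsf b$ compactly supported in $\Omega_0\cap\{t\geq\rho^{1/2}\}$,
\[
\norm{W(\sqrt\tau|\mathsf b|+|\nabla\mathsf b|)}_{L^{n/\eps}}\lesssim\norm{W\cL\mathsf b}_{L^{n/\eps}}.
\]
By \eqref{eq_cap} we may take $\mathsf b=\chi(t/\rho^{1/2})\sa$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The terms containing derivatives of $\chi$ are at most $(2\rho^{1/2})^{\sqrt\tau}e^{C\tau}\leq1$. We use \eqref{eq_sys} and absorb its last two terms. Since $W\geq\tau^{-2\sqrt\tau}\geq\rho^{\eps/2}$ for $t\geq\tau^{-2}$, we obtain
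\begin{equation}\label{eq_abound}
\norm{|\sa|+|\nabla\sa|}_{L^{n/\eps}(\Omega_0\cap\{t>\tau^{-2}\})}\lesssim\rho^{-\eps/2}.
\end{equation}

\textbf{Step 5. Conclusion:}
Let $\norm q_{B_1}=1$, so that $q$ is bounded in $C^3(B_{1/2})$, and fix $y\in\Omega_0$. By \eqref{eq_N1} we may subtract an affine function of $Y$ and assume that $q(y)=0$ and $\nabla q(y)=0$. Then $\rho^{-2}q=\hat p_y+O(\rho)$ in $\cH_y$ for some bounded $p\in\cP_2$. Each linear function $(p^i)_y$ is within $O(\rho)$ of an affine function of $Y$, so $\sa(p^i)=O(\rho\,\mathsf m)$ by \eqref{eq_N1} and \eqref{eq_cons}. Now \eqref{eq_cons} and \eqref{eq_da} give
\[
|\nabla Nq(y)|\lesssim\rho^2(|\nabla\sa|+\mathsf m)\lesssim\rho^2(1+|\sa|+|\nabla\sa|).
\]
The proposition follows from \eqref{eq_abound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
We show that $(H_\tau)$ implies $(H_{(1+\eps)\tau})$. By \eqref{eq_N1} and \eqref{eq_step}, it suffices to prove $|h(y)|\leq r(y)^{(1+\eps)^2}$ at points $y\in S$ where $\Sigma_\tau(\theta(y))\geq\tau/\log^2\tau$. At such a point $\theta(y)>-3c_0/2$, and so $y\in B_{c_1/4}$.

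Put $t_0=\theta(y)-2\tau^{-2}$ and $\rho=r(y)^{1-3\eps}$. In $\{\theta>t_0\}$ we have $r\leq2r(y)$, and hence $|h|\leq\rho$ and $r^{1-\eps}\leq\rho^{1+\eps}$. By Proposition \ref{prop_loc}, the hypotheses of Proposition \ref{prop_mom} hold.

The functions $h^{kl}D_{kl}q_\nu=-P_2Nq_\nu$ are bounded in $C^{1,\alpha}$. We average them against an even mollifier of radius $s=\rho^{1-\alpha/3}$ centered at $y$, and integrate by parts once. Proposition \ref{prop_mom} and \eqref{eq_hq} give
\[
|h(y)|\leq Cs^{1+\alpha}+Cs^{-1-\eps}\rho^{2-\eps}\leq\rho^{1+\alpha/4}\leq r(y)^{(1+\eps)^2},
\]
since $\eps=\alpha/100$. This completes the induction.

Thus \eqref{eq_H} holds along a sequence $\tau\to\infty$, with $\delta$ fixed. On the neighborhood $\{\theta>-c_0\}$ of the origin we have $\sigma_\tau\to\infty$, so $h=0$ there. In the original harmonic coordinates, the matrices $A_j=(\det g_j)^{1/2}g_j^{-1}$ therefore satisfy $A_2=fA_1$ near $0$ for a scalar function $f$. Both matrices are divergence free, so $A_1\nabla f=0$. Since $f=1$ in $D$, we get $A_1=A_2$ near $0$. As $n\geq3$, this means that $g_1=g_2$ near $0$.
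\end{proof}

\section{Compact manifolds}\label{sec_global}

We now deduce Theorem \ref{thm_main} from Theorem \ref{thm_local}. Step 1 is a boundary determination argument that needs only $C^{1,\alpha}$ coefficients. The remaining steps follow \cite{LU01,LLS20,OA26a}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
\textbf{Step 1. The boundary:}
Fix $p\in\Gamma$. Choose $f^1,\dots,f^{n-1}\in C_c^\infty(\Gamma)$ that form coordinates on $\Gamma$ centered at $p$. Choose also a nonzero $f^n\geq0$ in $C_c^\infty(\Gamma)$ that vanishes near $p$. By the Hopf lemma, their harmonic extensions to $M_j$ give a $C^{2,\alpha}$ chart $X_j$ onto a half-ball in $\{x_n\geq0\}$. In these charts the matrices $A_j=(\det g_j)^{1/2}g_j^{-1}$ are $C^{1,\alpha}$ and divergence free. Let $H=A_1-A_2$. The coordinate functions have the same fluxes for both metrics, so $He_n=0$ on $\{x_n=0\}$.

We claim that $H$ and $\p_nH$ vanish at each point $x_0$ of the flat boundary. For $f\in C_c^\infty(\R^{n-1})$ and small $s>0$, let $u_j$ be harmonic in $M_j$ with boundary value $f_s=f((\cdot-x_0)/s)$. The standard Poisson kernel bounds (see \cite{GW82}) give
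\[
|\nabla^ku_j(x)|\leq Cs^{n-1}(s+|x-x_0|)^{1-n-k},\qquad k=0,1.
\]
As $s\to0$, the functions $u_j(x_0+s\,\cdot)$ converge locally in $C^1$ to the decaying half-space solutions $U_j$ for the constant matrices $A_j(x_0)$. By dominated convergence,
\[
s^{2-n}\Lambda_{g_j,\Gamma}(f_s,f_s)\to c_n\int_{\R^{n-1}}\big(A_j^{nn}\,A_j\xi\cdot\xi-(A_je_n\cdot\xi)^2\big)^{1/2}|\hat f(\xi)|^2\,d\xi,
\]
where $A_j$ is evaluated at $x_0$. Since $f$ is arbitrary and $He_n=0$, we get $H=0$ on the boundary, and $U_1=U_2=U$. Now $\dv H=0$ implies that $(\p_nH)e_n=0$ there.

For a fixed cutoff $\chi$ equal to $1$ near $x_0$, equality of the data gives
\[
\int A_1\nabla u_1\cdot\nabla(\chi u_2)\,dx=\int A_2\nabla u_2\cdot\nabla(\chi u_1)\,dx.
\]
Hence $\int\chi H\nabla u_1\cdot\nabla u_2\,dx=O(s^{2n-2})$. Dividing by $s^{n-1}$ and letting $s\to0$, we find
\[
\int_{x_n>0}x_n\,\p_nH(x_0)\nabla U\cdot\nabla U\,dx=0.
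\]
By Plancherel's theorem, this is the integral of $(\p_nH(x_0)\xi\cdot\xi)|\hat f(\xi)|^2$ against a positive even weight. Thus $\p_nH(x_0)=0$.

\textbf{Step 2. A common open set:}
Extend $M_1$ and $g_1\in C^2_*$ across the boundary near $p$, and extend $X_1$ to a $C^{2,\alpha}$ chart. Push the boundary smoothly outward in a small part of this chart. This gives a compact manifold $\widehat M_1$, and we arrange that the added open set $E$ is connected.

Attach $\overline E$ to $M_2$ using the charts $X_j$, and put $g_2=g_1$ on it. By Step 1, the result $\widehat M_2$ is a $C^{2,\alpha}$ manifold with a $C^{1,\alpha}$ metric. Let $G_j$ be the Green operator of $\widehat M_j$. For $f\in C_c^\infty(E)$, the trace of $G_1f$ on $\p M_1$ has compact support in $\Gamma$. Its harmonic extension to $M_2$ has the same flux on $\Gamma$, and so it continues $G_1f|_E$ to a solution on $\widehat M_2$. Thus $G_1=G_2$ in $E\times E$.

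\textbf{Step 3. Continuation:}
Fix a ball $E_0\Subset E$ and put $I_j(x)=G_j(x,\cdot)|_{E_0}\in L^1(E_0)$. The map $I_j$ is continuous on $\widehat M_j$ and vanishes exactly on the boundary. By unique continuation it is injective in the interior.

Consider the connected open sets $V\supset E$ in the interior of $\widehat M_1$ that admit a $C^1$ local isometry $F$ into $\widehat M_2$ with $I_2\circ F=I_1$. These maps are injective and agree on overlaps, so there is a largest such set $V$. Unique continuation in $y$ gives $G_1(x,y)=G_2(F(x),F(y))$ for $x,y\in V$.

Suppose that $V$ is not the whole interior. Then some coordinate ball contained in $V$ has on its boundary an interior point $p_1\notin V$. By compactness and the properties of $I_2$, $F(x)$ converges to an interior point $p_2$ as $x\to p_1$, and $I_2(p_2)=I_1(p_1)$. Neither point lies in $\overline E_0$.

By Runge approximation there are $f_1,\dots,f_n\in C_c^\infty(E_0)$ such that the functions $G_1f_k$ are coordinates at $p_1$. The functions $G_2f_k$ are coordinates at $p_2$, because the Gram matrices of the differentials agree by continuity. In these harmonic coordinates, $F$ is the identity on a ball $D$ with $p_1\in\p D$.

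Harmonic functions for a $C^2_*$ metric are locally $C^3_*$. Indeed, $g_1^{kl}\p_{kl}u\in C^1_*$, and one interpolates between the $C^{1/2}\to C^{5/2}$ and $C^{3/2}\to C^{7/2}$ Schauder estimates. So the first derivatives of $g_1$ are log-Lipschitz in harmonic coordinates. Theorem \ref{thm_local} now shows that the identity map in these coordinates is an isometry near $p_1$. It satisfies $I_2\circ F=I_1$ by unique continuation. This contradicts the maximality of $V$.

\textbf{Step 4. Conclusion:}
The map $F$ between the interiors is proper, since $I_j$ vanishes exactly on the boundary. It is also open, and hence it is onto. It is the identity on $E$, so it restricts to an isometry between the interiors of $M_1$ and $M_2$. This extends to the metric completions $M_1$ and $M_2$, and the extension fixes the part $\Gamma_0$ of $\Gamma$ along which $E$ was attached. The transformation law for the Christoffel symbols expresses $\p^2F$ in terms of $\p F$ and $C^\alpha$ coefficients. Therefore $F$ and $F^{-1}$ are $C^{2,\alpha}$ up to the boundary.

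Finally, let $f\in C_c^\infty(\Gamma)$, and let $u_j^f$ be its harmonic extension to $M_j$. The $g_1$-harmonic functions $u_1^f$ and $u_2^f\circ F$ have the same Cauchy data on $\Gamma_0$, so they coincide. Thus $f\circ F=f$ on $\Gamma$ for every such $f$, and $F|_\Gamma=\mathrm{Id}$.
\end{proof}

\end{document}
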